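# An Optimal Monotone Circuit for Majority

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct monotone circuits of size $O(n\log\log n)$ for the majority of $n$ bits. This improves the $O(n\log n)$ bound given by the sorting network of Ajtai, Komlós and Szemerédi [1]. More generally, testing whether at least $k$ of $n$ bits are ones takes $O(n\log\log k)$ monotone gates. We also include a proof that these sizes are optimal up to a constant factor.

The construction rests on a circuit that counts the ones of a sparse input. It simulates a sorting network inside small hash tables, and it resolves collisions without negations by using some of the ones being counted as priorities.

## 1 Introduction

Counting is among the oldest tasks studied in circuit complexity. The threshold function $T^n_k$ accepts $x\in\{0,1\}^n$ if its weight $|x|$ is at least $k$. Majority is the case $k=\lceil n/2\rceil$. With negations, these functions have circuits of linear size, because $|x|$ can be computed in binary. A *monotone* circuit has only AND and OR gates of fan-in two, and cannot compute the binary digits of $|x|$.

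The usual substitute is to sort. The AKS network [1] gives size $O(n\log n)$ for majority, and Kochol [4] obtained $O(n\log k)$ for $T_k^n$. Later work improved the constants and lower-order terms for fixed $k$ [5, 9]. The published lower bounds we know of are linear [3, 9], leaving the monotone complexity of majority between $n$ and $n\log n$.

For comparator networks, Alekseev [2] proved that selection needs $\Omega(n\log k)$ comparators when $k\le n/2$. A circuit, however, may use a value more than once. In this paper we show that this reduces the cost per input exponentially.

**Theorem 1.** *For $4\le k\le\lceil n/2\rceil$, the function $T_k^n$ has a monotone circuit of size $O(n\log\log k)$. In particular, majority has a monotone circuit of size $O(n\log\log n)$.*

Larger thresholds follow by exchanging AND and OR. If AND and OR are read as minimum and maximum, the same circuit selects the $k$-th largest of $n$ real numbers. Theorem 1 follows from a statement about sparse inputs.

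**Theorem 2.** *There is a constant $c_0$ such that, for all large $n$, some monotone circuit of size $O(n\log\log n)$ outputs $|x|$ in unary whenever $|x|\le n/\log^{c_0}n$.*

These constructions are the main contribution of the paper. So that their optimality can be checked, we also give a short proof of the corresponding lower bound.

**Theorem 3.** *For $4\le k\le\lceil n/2\rceil$, every monotone circuit for $T_k^n$ has size $\Omega(n\log\log k)$.*

**Related work.** Leighton, Ma and Suel [6] gave selection networks of size $O(n\log\log k)$ that succeed on most input permutations. By Alekseev's bound, networks of that size cannot succeed on all of them. Our circuits are correct on every input, and randomness serves only to choose their wiring.

We borrow several ideas from routing and parallel computation. Peeling a sparse set through an expander appears in Pippenger's self-routing superconcentrators [8]. Storing several copies of a value and consulting a majority of them is as in Upfal and Wigderson [11]. Bit-fixing routes with random endpoints are as in Valiant and Brebner [12]. Our priorities come from serving the longest queue, a policy studied by Tassiulas and Ephremides [10].

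The difficulty in using these ideas is that a monotone circuit cannot withdraw a connection: adding ones to the input only opens more of them. We therefore increase a value whenever its copies are about to be corrupted. A cap on each old copy then keeps it below the new value, where it does no harm.

Section 2 proves Theorem 2. Section 3 derives Theorem 1, and Section 4 proves Theorem 3.

## 2 Counting Sparse Inputs

**Preliminaries and notations.** Logarithms are binary, $n$ is sufficiently large, and $(a)_+=\max(a,0)$. We use the AKS theorem [1]: $M$ wires can be sorted by a comparator network of depth $O(\log M)$.

A *number of range $M$* is an integer $a\in[0,M]$ carried on the $M$ wires $[a\ge1],\dots,[a\ge M]$. Monotone circuits support the following operations.

- A fixed nondecreasing function of one number is free, since each output wire is an input wire or a constant.
- The minimum or maximum of two numbers, or the product of a number and a bit, costs $O(M)$ gates.
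- A sum of numbers of total range $M$ costs $O(M\log M)$ gates, by sorting their wires.
- The median of $d$ numbers costs $O(Md\log d)$ gates.

If a bound on a number holds for all inputs under consideration, we keep only that many of its wires. Some wires will be declared *spare*. Their ones are added to the count at the end.

Set $\lambda=\lceil\log n\rceil$ and
$$d=1000\lambda^3,\quad \Delta=3\lambda d^2,\quad \theta=d^2/100,\quad J=8\Delta\lambda,\quad D=\lambda^2 .$$
Let $W\ge\Delta^2\lambda$ be an integer, to be fixed later, and let $E=(D+2)W$. A quantity is *small* if it is at most $(\lambda W)^{O(1)}$, with an absolute exponent.

A *resource system* gives each of $N$ items a set of $\Delta$ resources. Items described with fewer resources receive private ones to make up the difference. The system is *$K$-expanding* if, for every set $S$ of at most $K$ items, there are at most $\theta|S|/2$ pairs consisting of an item of $S$ and a resource that it shares with another item of $S$.

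**Main results.** We begin with the subroutine that turns ones into priorities. An item that supplies enough ones obtains a clear lead on most of its resources, and no ones are created or lost.

**Lemma 1.** *There is a small integer $R$, depending only on $\lambda$ and $W$, with the following property. For every $K$-expanding system with $K\le n/2$, there is a monotone circuit that maps numbers $c_u\in[0,R]$ to numbers $Z_u\in[0,JE]$ and spare wires. Its numbers of gates and spare wires per item are small. If at most $K$ of the $c_u$ are nonzero, then:*

1. *$\sum_u c_u$ equals $\sum_u Z_u$ plus the number of ones on the spare wires.*
2. *If $c_u=0$, then $Z_u=0$.*
3. *If $c_u=R$, then $Z_u>2E$ and at most $d^2/16$ resources of $u$ are contested. A resource of $u$ is* contested *if it also belongs to some $v\ne u$ with $Z_v\ge Z_u-2E$.*

*Proof.* Put $Q=8E$, $A=(\Delta-\theta)Q$, $T=\Delta\lambda$, $\nu^*=T\Delta$ and $R=\nu^*A$.

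For a vector $y$ of numbers, let $\mathrm{Dec}(y)$ subtract one from the first largest coordinate, and let $\mathrm{Dec}(0)=0$. This is a monotone operation, because
$$\mathrm{Dec}(y)_a=\max\Big\{(y_a-1)_+,\ \min\big(y_a,\ \max\{\max_{b<a}y_b,\ \max_{b>a}(y_b-1)_+\}\big)\Big\},$$
where empty maxima are zero. Using prefix and suffix maxima, it takes $O(1)$ operations per coordinate. The removed unit is the bit $[\max y\ge1]$, which we declare spare. For integers $c\ge0$ we have $\mathrm{Dec}(y+c\mathbf 1)\le \mathrm{Dec}(y)+c\mathbf 1$.

Define $\mathrm{Serve}(Z)$ as follows. Split each $Z_u$ into the $\Delta$ shares $\lfloor (Z_u+i)/\Delta\rfloor$, $0\le i<\Delta$, one for each resource of $u$. Each resource applies $\mathrm{Dec}$ to its vector of shares $Q$ times. Each item then adds up its remaining shares.

Cut $c_u$ into the pieces $\alpha^\nu_u=\min(A,(c_u-(\nu-1)A)_+)$ for $1\le\nu\le\nu^*$. Starting from $Z^0=0$, compute
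$$Z^{\nu}=\big\lfloor(1-1/T)\,\mathrm{Serve}(Z^{\nu-1})\big\rfloor+\alpha^{\nu},$$
and output $Z=Z^{\nu^*}$. The discarded amounts $\lceil \mathrm{Serve}(Z^{\nu-1})/T\rceil$ are spare. Properties 1 and 2 are immediate.

*The range.* Repeatedly remove from the support of $c$ all items that share at most $\theta$ resources with the other remaining items. By expansion, each round removes at least half of the items, so there are at most $\lambda$ rounds. Put $y_u=i\Delta Q$ if $u$ is removed in round $i$, and $y_u=0$ outside the support.

In at least $\Delta-\theta$ resources, an item of the support has a share of $y$ that exceeds all others by at least $Q$. It loses $Q$ in each of them. Hence $\mathrm{Serve}(y)_u\le y_u-A$ on the support. Induction gives $Z^\nu_u\le y_u\le\lambda\Delta Q=JE$. All ranges are therefore small, and so is the cost per item.

*Property 3.* For the analysis, run one more step with $\alpha^{\nu^*+1}=\alpha^{\nu^*}$. Let $\delta_\nu=\max_u(Z^{\nu+1}_u-Z^\nu_u)_+$. Adding $c\Delta$ to every item adds $c$ to every share, so
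$$\mathrm{Serve}(Z^{\nu+1})\le\mathrm{Serve}(Z^\nu)+(\delta_\nu+\Delta)\mathbf 1.$$
The pieces $\alpha^\nu$ are nonincreasing in $\nu$. Thus $\delta_{\nu+1}\le(1-1/T)\delta_\nu+\Delta+1$. Since $\delta_0\le A$,
$$\delta_{\nu^*}\le e^{-\Delta}A+T(\Delta+1)\le Q-1 .$$

Suppose $c_u=R$. Then $u$ receives $A$ in every step, so $Z_u\ge A>2E$. In the extra step, discounting and rounding cost it at most $JE/T+1=Q+1$, and its value rises by at most $Q-1$. Therefore $\mathrm{Serve}$ takes at least $A-2Q=(\Delta-\theta-2)Q$ from it.

Consider a contested resource in which $u$ loses $a>0$. A rival's share starts at most $2E/\Delta+2\le2E$ below that of $u$, and it loses at most $Q-a$. Just before its last decrement, the share of $u$ is a largest one. So $a-1\le 2E+Q-a$, which gives $a\le3Q/4$. Every other resource takes at most $Q$. The number of contested resources is thus at most $4(\theta+2)\le d^2/16$. ∎

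Expanding systems come from the following standard estimates.

**Lemma 2.**

(a) *Take $d'\ge\lambda^3$ independent uniformly random maps from a set of size at most $n$ to $[m]$, and let $K\le m/\lambda^2$. With probability at least $1-1/n$, every set $S$ of size at most $K$ has at most $d'|S|/(1000\lambda)$ pairs $(u,j)$ for which $u\in S$ collides with another element of $S$ under map $j$.*

(b) *Let $N\le n$, $\Lambda\ge\lambda^2$ and $K=o(N/\Lambda^2)$. There are $1000$ partitions of $[N]$, each into at most $\lceil N/\Lambda\rceil$ cells of size at most $2\Lambda$, with the following property. Every set $S$ of size at most $K$ has at most $4|S|$ pairs $(u,\tau)$ for which $u\in S$ shares its cell in partition $\tau$ with another element of $S$.*

*Proof.* Fix $S$ of size $a$ and reveal its hash values one at a time. Call a value a repeat if it has already appeared under the same map. The number of colliding pairs is at most twice the number of repeats. If each of $z$ values is a repeat with conditional probability at most $p$, then at least $y$ repeats occur with probability at most $(ezp/y)^y$.

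For (a), take $z=d'a$, $p=K/m$ and $y=z/(2000\lambda)$. The bound is at most $2^{-\lambda^2a/2000}$. Sum it over the at most $n^a$ sets of each size.

For (b), use $1000$ random maps to $[\lceil N/\Lambda\rceil]$. A Chernoff bound gives the cell sizes with probability $1-o(1)$. Take $z=1000a$, $p=a\Lambda/N$ and $y=2a$. After multiplying by $\binom Na\le(eN/a)^a$, the bound is $(O(\Lambda^2a/N))^a$. Its sum over $a\le K$ is $o(1)$. ∎

We now build the counting circuit.

**Theorem 2 (restated).** *There is a constant $c_0$ such that, for all large $n$, some monotone circuit of size $O(n\log\log n)$ outputs $|x|$ in unary whenever $|x|\le n/\log^{c_0}n$.*

*Proof.* Put $s=Jd$, $\Lambda=sJ$ and $\chi=2000\Lambda$. We choose three more parameters, in this order.

- $W$ is a sufficiently large fixed power of $\lambda$.
- $B$ is $s$ times a sufficiently large fixed power of $\lambda$. Every small quantity below is then at most $B/\lambda$.
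- $m=2^r$ is the largest power of two below $n/\lambda^{c}$, for a sufficiently large constant $c$.

Let
$$\ell=BJ,\quad L=W\ell,\quad L_0=\chi(D+1)R,\quad N=\lceil n/(L+L_0)\rceil,\quad K=\lfloor m/\lambda^2\rfloor.$$
We assume $|x|\le K/\chi$, which holds for a suitable $c_0$.

Pad the input with zeros and divide it into $N$ *blocks* of $L+L_0$ bits. Fix partitions of the blocks into *cells* as in Lemma 2(b). Two blocks are *neighbors* if they share a cell. A block has at most $\chi$ neighbors, counting itself. Color the blocks greedily with $\chi$ colors so that distinct neighbors have different colors.

Fix a network that sorts $N$ values into decreasing order, padded with empty layers to depth $D$. Its layers $\mathcal L_1,\dots,\mathcal L_D$ act on vectors of numbers by minimum and maximum. For each *stage* $t=0,\dots,D$ we use a $K$-expanding resource system on $[N]$. These systems are specified in Claims 4 and 5, and they do not depend on the input.

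> **Step 0: Collect ones for the priorities.** Sort each block $u$. Let $a_u\in[0,L]$ be the number of its ones beyond the first $L_0$. Cut its first $L_0$ wires into $\chi$ pieces of length $(D+1)R$, and give one piece to each neighbor. Each block adds what it receives and keeps up to $(D+1)R$ of it, as a number $C_u$. The excess and the unused pieces are spare.
>
> **Step 1: Compute the priorities.** For $0\le t\le D$, put $C_u^t=\min(R,(C_u-(D-t)R)_+)$. Pass $C^t$ through the first $t$ layers to obtain $c^t$. Apply Lemma 1 to $c^t$, with the system of stage $t$, to obtain $Z^t$.
>
> **Step 2: Make transfers between neighbors.** Redistribute some of the ones of $a$, as described below. This defines a vector $g^0$ and more spare wires.
>
> **Step 3: Simulate the sorting network.** Define $X^t=g^t+Z^t$ for $t\ge0$ and $g^t=\mathcal L_t(X^{t-1})$ for $t\ge1$. For each $t$, compute hash tables that represent $X^t$.
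>
> **Step 4: Add.** Decode $X^D_1,\dots,X^D_K$. Output their sum plus the number of ones on all spare wires.

The vectors $g^t$ and $X^t$ are never written out in full.

**The transfers.** Split $a_u$ into the $W$ numbers $b_{u,\rho}=\lfloor(a_u+\rho)/W\rfloor$, $0\le\rho<W$. Each has range $\ell$ and equals $q_u$ or $q_u+1$, where $q_u=\lfloor a_u/W\rfloor$.

Number the triples in $[J]\times[1000]\times[2\Lambda]$ lexicographically by *keys* $1,\dots,J\chi$. All keys are less than $B$. Write $\kappa(i,\tau,u)$ for the key of $(i,\tau,p)$, where $p$ is the position of $u$ in its cell of partition $\tau$. Define
$$\varphi_\kappa(b)=\lfloor(b+\kappa)/B\rfloor,\qquad f(b)=b-\sum_{\kappa=1}^{J\chi}\varphi_\kappa(b).$$
Different $\varphi_\kappa$ increase at different arguments. Hence $f(0)=0$ and $f(b+1)-f(b)\in\{0,1\}$. Also $\varphi_\kappa(b)\le J$ for $b\le\ell$.

Block $u$ receives the small numbers
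$$w_{u,i,\tau,\rho}=\sum_{v}\varphi_{\kappa(i,\tau,u)}(b_{v,\rho}),$$
where $v$ ranges over the other blocks in its cell of partition $\tau$. The pair $(v,\kappa)$ determines $(i,\tau,u)$, so each number $\varphi_\kappa(b_{v,\rho})$ is used at most once. The unused numbers are spare. Put
$$w_u=\sum_{i,\tau,\rho}w_{u,i,\tau,\rho},\qquad g^0_u=\sum_\rho f(b_{u,\rho})+w_u .$$
The transfers will let us read $g^0_u$ from a sum over its cell in Claim 4.

Call $u$ *active* at stage $t$ if $c^t_u=R$.

**Claim 1.** *If $g^t_u>0$, then $u$ is active at stage $t$. Moreover, the sum in Step 4 equals $|x|$.*

*Proof.* At most $\chi|x|\le K$ of the $C_u$ are nonzero. So each $c^t$ has at most $K$ nonzero entries, and Lemma 1 applies.

If $g_u^0>0$, some neighbor $v$ has $a_v>0$ and gives $u$ a full piece. Hence $c^0_u=R$.

Let $t\ge1$. Induction and Lemma 1 give $[X^{t-1}>0]\le[c^{t-1}>0]$ coordinatewise. Also, $C^{t-1}_u>0$ implies $C^t_u=R$. Layers are monotone and commute with thresholding, so
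$$[g^t>0]\le\mathcal L_t\cdots\mathcal L_1[C^{t-1}>0]\le\mathcal L_t\cdots\mathcal L_1[C^t\ge R]=[c^t\ge R].$$

In particular, $X^D$ vanishes wherever the sorted vector $c^D$ does, so it vanishes after position $K$. Every step conserves ones when the spare wires are included. ∎

**The tables.** The circuit explicitly computes the approximations
$$G^0_u=W\big(f(q_u)+1+\lceil w_u/W\rceil\big),\qquad G^t=\mathcal L_t\big(G^{t-1}+W\lceil Z^{t-1}/W\rceil\big).$$
By induction,
$$g^t_u\le G^t_u\le g^t_u+(t+2)W\le g^t_u+E. \tag{1}$$

At stage $t$, say that $u$ is *open at level* $i\in[J]$ if it is active and $Z^t_u>(i-1)E$. This condition is the AND of two wires. Define the cap $U^t_{u,i}$ to be $G^t_u+iE$ if $u$ is open at level $i$, and zero otherwise. All of $X$, $G$ and $U$ exceed $L$ by at most a small amount, so we give them range $2L$. Since $G$ and $U$ are multiples of $W$, each needs only $O(\ell)$ distinct wires.

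For an active $u$, put $h=\lceil Z^t_u/E\rceil\ge3$ and call $h-1$ and $h$ its *top levels*. If $Z^t_v<Z^t_u-2E$, then $Z^t_v<(h-2)E$. Therefore:

$$\text{No other holder of an uncontested resource of $u$ is open at a level $\ge h-1$.}\tag{2}$$

Stage $t$ has fixed addresses $\sigma^t_j(u)\in\{0,1\}^r$ for $j\in[d]$. For each $i\in[J]$ and $j\in[d]$ it has a table $H^t_{i,j}$, whose $m$ entries are numbers of range $2L$. We maintain the following invariant.

> **Invariant.** If $u$ is active at stage $t$ and $i$ is a top level of $u$, then $H^t_{i,j}[\sigma^t_j(u)]=X^t_u$ for at least $3d/4$ values of $j$.

All other entries may be arbitrary. The next claim shows that they do not affect decoding.

**Claim 2.** *Let $y_{i,j}$ be numbers. If $u$ is active at stage $t$, suppose that for each of its top levels $i$, more than $d/2$ of the $y_{i,j}$ equal $X^t_u$. Then*
$$X^t_u=\max\Big\{Z^t_u,\ \max_i\min\big(U^t_{u,i},\ \operatorname{median}_j y_{i,j}\big)\Big\}. \tag{3}$$

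*Proof.* If $u$ is inactive, all caps are zero, and $X^t_u=Z^t_u$ by Claim 1. Suppose $u$ is active. Levels above $h$ have cap zero. For $i\le h-2$, (1) gives $U^t_{u,i}\le g^t_u+(h-1)E<X^t_u$. At both top levels the median is $X^t_u$. Finally, $U^t_{u,h}\ge g^t_u+hE\ge X^t_u$. ∎

Each table entry is computed by its own subcircuit. To *deliver* numbers $y_u$ to the entries of stage $t$, we give entry $H^t_{i,j}[\alpha]$ the value
$$\max_{u:\ \sigma^t_j(u)=\alpha}\ [u\text{ is open at level }i]\cdot y_u .$$
This costs $O(Jd)$ gates per distinct wire delivered. An entry with exactly one open item receives that item's data.

**Entering the tables.** Delivering the numbers $a_u$ themselves would cost $\Theta(nJd)$ gates. We first compress each cell by a factor of about $s=Jd$. The idea is to round every block except the one of highest priority up to a multiple of $B$, and then add.

Fix a cell of partition $\tau$ and a parity $\varepsilon\in\{0,1\}$. Pad the cell to size $2\Lambda$ with empty blocks that are never open. Consider only the levels $i\equiv\varepsilon\pmod 2$ of stage $0$. Let $\eta_v$ be the maximum of $\lceil i/2\rceil$ over those levels at which $v$ is open, and let $\eta=\max_v\eta_v$. Let $\kappa$ be the maximum of $\kappa(i,\tau,v)$ over the same open pairs $(i,v)$. Empty maxima are zero. For each $\rho$, compute
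$$\Sigma_\rho=\sum_v\max\Big\{b_{v,\rho}+2B(\eta_v+1),\ B\big(\varphi_\kappa(b_{v,\rho})+1+2\eta\big)\Big\}+(s-1)\max_v(\ell\eta_v+q_v)$$
and $Y_\rho=\lceil\Sigma_\rho/s\rceil$. These are monotone operations, since $\varphi_\kappa(b)$ is a nondecreasing function of $b+\kappa$. As $\ell=BJ$ and $\Lambda=sJ$, the range of $\Sigma_\rho$ is $O(\Lambda\ell)$. The range of $Y_\rho$ is $O(\Lambda\ell/s)$.

**Claim 3.** *Let $u$ be an active block of the cell, and let $i$ be its top level of parity $\varepsilon$. Suppose no other block of the cell is open at a level $\ge h-1$. Then*
$$Y_\rho=b_{u,\rho}+(B/s)\,w_{u,i,\tau,\rho}+\gamma_i,$$
*where the integer $\gamma_i$ depends only on $i$.*

*Proof.* We have $\eta=\eta_u=\lceil i/2\rceil$ and $\kappa=\kappa(i,\tau,u)$. For $v\ne u$ we have $\eta_v\le\eta-1$. Note that $b<B(\varphi_\kappa(b)+1)<b+2B$. So $u$ contributes the first term of its maximum, and every other block contributes the second. Since $q_v\le\ell$, the last maximum equals $\ell\eta+q_u$. Therefore
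$$\Sigma_\rho=sq_u+(b_{u,\rho}-q_u)+Bw_{u,i,\tau,\rho}+\big[2B(\eta+1)+(2\Lambda-1)B(1+2\eta)+(s-1)\ell\eta\big].$$
The bracket depends only on $i$, and $s$ divides both $B$ and $\ell$. Divide by $s$ and round up, using $b_{u,\rho}-q_u\in\{0,1\}$. ∎

**Claim 4.** *Stage $0$ has a $K$-expanding system and tables that satisfy the invariant.*

*Proof.* Assign to each $j\in[d]$ a partition $\tau(j)$, using each partition $\lambda^3$ times. Independently for each $j$, give every cell of partition $\tau(j)$ a uniformly random address. Let $\sigma_j^0(u)$ be the address of the cell of $u$. The resources of $u$ are the triples $(j,j',\sigma^0_j(u))$ for $j,j'\in[d]$.

Let $|S|\le K$. Shared cells account for at most $4d|S|/1000$ colliding pairs $(u,j)$. By Lemma 2(a), collisions between distinct cells account for at most $d|S|/1000$ more. This holds for all $S$ with probability $1-O(1/n)$. Each pair corresponds to $d$ resources, giving at most $\theta|S|/2$ in total. So the system is $K$-expanding.

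Consider an entry of $H^0_{i,j}$, and write $\tau=\tau(j)$. Deliver to it $q_u$, the numbers $w_{u,i,\tau,\rho}$, and the remainder
$$Z^0_u+\sum_{(i',\tau')\ne(i,\tau)}\ \sum_\rho w_{u,i',\tau',\rho}.$$
Also deliver the numbers $Y_\rho$ for partition $\tau$ and the parity of $i$. These are delivered once per cell, where a cell is open at level $i$ if one of its blocks is.

From the received values $q$, $w$ and $Y_\rho$, the entry computes
$$F_\rho=\max_{0\le z\le w}\Big\{z+f\big(\min(q+1,\ (Y_\rho-\gamma_i-zB/s)_+)\big)\Big\}.$$
This is a monotone computation: the term for each constant $z$ is multiplied by the bit $[w\ge z]$. The entry outputs $\sum_\rho F_\rho$ plus the remainder.

Let $u$ be active and let $i$ be a top level of $u$. By Lemma 1, at most $d/16$ values of $j$ have contested resources. For every other $j$, (2) shows that the entry at $\sigma^0_j(u)$ receives the data of $u$ and of its cell. Blocks in that cell share the address of $u$, so (2) also gives the hypothesis of Claim 3.

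The term $z=w$ is therefore $w+f(b_{u,\rho})$. Every earlier term is at most
$$w-1+f(q_u+1)\le w+f(q_u)\le w+f(b_{u,\rho}).$$
Hence $F_\rho=w_{u,i,\tau,\rho}+f(b_{u,\rho})$, and the entry equals $X^0_u$. ∎

**Claim 5.** *Each stage $t\ge1$ has a $K$-expanding system and tables that satisfy the invariant.*

*Proof.* Choose all addresses $\sigma^t_{j'}(u)$ independently and uniformly. Item $u$ has two *sources*: $v_1(u)=u$ and its partner $v_2(u)$ in layer $t$. An unmatched item is its own partner. Both source maps are permutations.

For $\beta\in\{1,2\}$ and $j,j'\in[d]$, define a *route* $z_0,\dots,z_r$. The string $z_p$ consists of the first $p$ bits of $\sigma^t_{j'}(u)$ followed by the last $r-p$ bits of $\sigma^{t-1}_j(v_\beta(u))$. Item $u$ has two kinds of resources:

- route resources $(\beta,j,j',p,\mathrm{color}(v_\beta(u)),z_p)$, for all $\beta,j,j'$ and $1\le p\le r$;
- entry resources $(j,j',\sigma^t_{j'}(u))$, for all $j,j'$.

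There are $d^2(2r+1)\le\Delta$ of them.

*Expansion.* Fix $\beta$, $p$, a source color, and the difference $j'-j$ modulo $d$. On the items with that source color, the resulting $d$ maps $u\mapsto z_p$ are independent and uniformly random. This holds also for $t=1$, because sources of one color lie in distinct cells. For fixed $j$, the entry resources likewise form $d$ independent random maps.

Apply Lemma 2(a) to all these families and sum. A set $S$ of size at most $K$ has at most $\Delta|S|/(1000\lambda)\le\theta|S|/2$ shared pairs. Over all stages, including stage $0$, there are only $\lambda^{O(1)}$ families. So one choice of addresses makes every system $K$-expanding, and we fix such a choice.

*The circuit.* For each tuple $(\beta,j,j',i,i')$ and each color, build a butterfly with nodes $(p,z)$, where $0\le p\le r$ and $z\in\{0,1\}^r$. Edges from layer $p-1$ to layer $p$ keep or change bit $p$. Node $(0,z)$ holds $H^{t-1}_{i,j}[z]$.

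An edge is *on* if it lies on the $(\beta,j,j')$-route of some $u$ that is open at level $i'$ of stage $t$ and whose source $v_\beta(u)$ has that color. This condition is an OR of available bits. Each later node takes the maximum of the values arriving over edges that are on, or zero if there are none.

For each $(\beta,i,j)$, entry $H^t_{i',j'}[\alpha]$ takes the maximum over all colors of the value at $(r,\alpha)$. Call the result $y^\beta_{i,j}$. We also deliver, as data of $u$:

- the numbers $Z^{t-1}$ and $U^{t-1}$ of both its sources;
- the number $Z^t_u$;
- a constant bit $\mu_u$, equal to one if layer $t$ puts the maximum at $u$.

The entry applies (3) to $y^1$ and $y^2$, obtaining $\xi_1$ and $\xi_2$. It outputs
$$\max\{\min(\xi_1,\xi_2),\ \mu_u\max(\xi_1,\xi_2)\}+Z^t_u .$$

*Correctness.* Let $u$ be active and let $i'$ be a top level of $u$. Call $j'$ good if fewer than $d/4$ resources of $u$ with this index are contested. By Lemma 1, at least $3d/4$ indices are good.

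Fix a good $j'$. Its $d$ entry resources all have the same holders, so none of them is contested. By (2), $u$ is the only open item at its entry. The deliveries are therefore correct, and butterflies of other colors contribute zero.

For each $\beta$, fewer than $d/4$ routes contain a contested resource. On every other route, (2) shows that the only edge that is on and enters a node of the route is the route's own edge. For these routes,
$$y^\beta_{i,j}=H^{t-1}_{i,j}[\sigma_j^{t-1}(v_\beta(u))]\quad\text{for all } i.$$
By the invariant for stage $t-1$, more than $d/2$ of the received values are correct at each top level of an active source. Claim 2 gives $\xi_\beta=X^{t-1}_{v_\beta(u)}$, so the entry equals $X^t_u$. ∎

Step 4 now applies (3) directly to the tables of stage $D$. By Claim 1, the circuit outputs $|x|$.

**Analysis of the size.** Let $P$ denote a power of $\lambda$ whose exponent is independent of our choices of $W$, $B$ and $m$. Recall that $NW\ell=O(n)$. The gates fall into the following classes.

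1. Sorting the blocks costs $O(n\log(L+L_0))=O(n\log\log n)$.
2. There are $O(WN/\Lambda)$ sums $\Sigma_\rho$. Given its last maximum, each costs $O(\Lambda\ell\log(\Lambda\ell))$. The total is $O(n\log\log n)$.
3. The last maximum in $\Sigma_\rho$ is computed once for all $\rho$. These maxima, the numbers $q$, $G$ and $U$, and their deliveries cost $O(N\ell P)=O(nP/W)$. This is $O(n)$ by the choice of $W$.
4. The $Y_\rho$ have total range $O(n/s)$, so delivering them costs $O(nJd/s)=O(n)$.
5. The rest of Steps 0 to 2, the remaining deliveries, and all control values cost a small amount per block. The number of spare wires per block is small too. Both totals are $O(n/\lambda)$ by the choice of $B$.
6. The table entries, the butterflies and the final decoding cost $m(\lambda WB)^{O(1)}$. This is $O(n)$ by the choice of $m$.
7. The final sum has range $2LK+O(n/\lambda)=O(n/\lambda)$, so it costs $O(n)$.

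The total is $O(n\log\log n)$. ∎

## 3 Threshold Functions

A monotone circuit that rejects every input of weight $k-1$ and accepts every input of weight $k$ computes $T_k^n$. So only these two weights need attention. For them, one round of averaging reduces the problem to two sparse instances.

We use the theorem of Marcus, Spielman and Srivastava [7]. For every $\delta\ge3$ and every $M$, there is a $\delta$-regular bipartite multigraph with $M$ vertices on each side whose biadjacency matrix has second singular value at most $2\sqrt{\delta-1}$.

**Theorem 1 (restated).** *For $4\le k\le\lceil n/2\rceil$, the function $T_k^n$ has a monotone circuit of size $O(n\log\log k)$.*

*Proof.* We first obtain size $O(n\log\log n)$ for any threshold. Let $\delta$ be an even integer of order $\log^{2c_0+1}n$. Pad the input with constants so that its length is $n'=M\delta^2=\Theta(n)$ and the threshold is $n'/2$.

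Sort blocks of $\delta^2$ bits to obtain numbers $a_v$. Split each $a_v$ into the $\delta$ shares $\lfloor(a_v+i)/\delta\rfloor$ and send one share along each edge of the graph above. Let $b_w\in[0,\delta^2]$ be the sum received at $w$. This preserves the total and costs $O(n\log\delta)$ gates.

Each $b_w$ is within $\delta$ of the average of $a$ over the edges at $w$. By the singular value bound and Cauchy–Schwarz, these averages have total distance at most $2n'/\sqrt\delta$ from the mean of $a$. If the padded input has weight $n'/2-1$ or $n'/2$, it follows that
$$\sum_w|b_w-\delta^2/2|\le \frac{2n'}{\sqrt\delta}+\frac{n'}\delta+1=o\Big(\frac{n}{\log^{c_0}n}\Big).$$

Let $\alpha$ be the number of ones among the wires $[b_w\ge i]$ with $i>\delta^2/2$. Let $\beta$ be the number of zeros among the remaining wires. The sum above equals $\alpha+\beta$, and the padded weight is $n'/2+\alpha-\beta$.

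Apply Theorem 2 to the first set of wires, obtaining $K'=O(n/\log n)$ wires that carry $\alpha$ ones. Apply its dual, with AND and OR and the two constants exchanged, to the second set. This gives $K'$ wires that carry $K'-\beta$ ones. Sort these $2K'$ wires, and accept if at least $K'$ of them are ones. This costs $O(n)$ further gates and is correct on both relevant weights.

The theorem follows when $n\le k^2$. For bounded $k$, the usual dynamic program has size $O(kn)$. In the remaining case, divide the input into groups of $k^2$ bits and apply Theorem 2 to each, keeping $k$ output wires per group. On inputs of weight at most $k$, this preserves the weight. It costs $O(n\log\log k)$ gates and leaves at most $2n/k$ wires. Repeat until at most $k^2$ wires remain, and then use the first construction. The costs decrease geometrically. ∎

## 4 A Matching Lower Bound

In a circuit with few gates per input, a local change can stop the effect of a variable close to where it enters. Many such changes together hide enough variables to cross the threshold unnoticed.

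**Theorem 3 (restated).** *For $4\le k\le\lceil n/2\rceil$, every monotone circuit for $T_k^n$ has size $\Omega(n\log\log k)$.*

*Proof.* The circuit has at least $n-1$ gates. Insert copy gates to make every fan-out at most two, increasing the size by a constant factor. Suppose the result has at most $cn$ nodes, including inputs, where $c$ is a positive integer. Distances are measured in the underlying undirected graph, which has degree at most four. Put
$$a=100c,\qquad M=200a\,9^a,\qquad b=4^{M+a+1},\qquad p=(200b)^2 .$$
We show that $k<100pb=2^{2^{O(c)}}$, which proves the theorem.

Identify inputs with subsets of $[n]$. Let $\mathrm{Av}(x,j)$ be the set of nodes whose values differ on $x$ and $x\cup\{j\}$. Every node of this set other than $j$ has a predecessor in it. Let $\mathcal B_r(g)$ be the set of variables within distance $r$ of node $g$.

Choose $j\in[n]$ and $r\in\{a+1,\dots,a+M\}$ uniformly, and put $S=[j-1]\cap\mathcal B_r(j)$. Then $|S|\le b$.

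**Claim 6.** *For every fixed $x_0$, we have $\Pr\big[|\mathrm{Av}(x_0\cup S,j)|\ge a\big]\le1/50$.*

*Proof.* Define $g_r(y)=g(x_0\cup(y\cap\mathcal B_r(g)))$. Let $\mathcal F_r(j)$ be the set of nodes $g$ with $g_r([j-1])\ne g_r([j])$. By monotonicity, these sets are disjoint for fixed $r$. So $\Pr[|\mathcal F_r(j)|\ge a]\le c/a=1/100$.

If $j\in x_0$, no node changes. Fix $j\notin x_0$ and write $y_r=x_0\cup([j-1]\cap\mathcal B_r(j))$. The *state* of $g$ at radius $r$ is the pair $(g(y_r),g(y_r\cup\{j\}))$. It has three possible values and is nondecreasing in $r$.

Explore $\mathrm{Av}(y_r,j)$ from $j$ by examining, in a fixed order, the states of successors of the nodes found so far. Stop when $a$ nodes have been found or none remain. This examines at most $2a$ nodes, all within distance $a$ of $j$. There are at most $9^a$ transcripts, and the radii giving any one transcript form an interval. So the radii $r-a$ and $r+a$ give the same transcript except with probability at most $2a9^a/M=1/100$.

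Suppose they do. Every examined node $g$ satisfies $\mathcal B_{r-a}(j)\subseteq\mathcal B_r(g)\subseteq\mathcal B_{r+a}(j)$. By monotonicity, every node found then belongs to $\mathcal F_r(j)$. Adding the two error probabilities proves the claim. ∎

Assume $k\ge100pb$. Draw $p$ independent pairs $(j_i,S_i)$ as above, and put $x=[w]\cup S_1\cup\dots\cup S_p$. The mean of $|x|$ is at most $pb$ at $w=0$, equals $n$ at $w=n$, and rises by at most one with each increment of $w$. Fix $w$ so that it lies in $(k-2-p/20,\ k-1-p/20]$.

Changing one pair changes $|x|$ by at most $b$. By the Efron–Stein inequality, the standard deviation of $|x|$ is at most $b\sqrt p=p/200$. Thus, with probability at least $0.99$,
$$k-2-p/10<|x|\le k-1. \tag{4}$$

Call $i$ good if all of the following hold:

- $j_i\notin[w]$;
- $j_i$ has distance more than $M+a$ from the output and from every other $j_{i'}$;
- $|\mathrm{Av}(x,j_i)|<a$.

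These conditions fail with probabilities at most $1/2$, $pb/n\le1/100$ and $1/50$. The last bound is Claim 6, applied after fixing the other pairs. So each $i$ is good with probability at least $2/5$, and at least $p/5$ indices are good with probability at least $1/4$. Fix an outcome in which this and (4) both hold.

The good variables are distinct and lie outside $x$. Adding all of them raises the weight to at least $k$. No gate has predecessors in two different good sets $\mathrm{Av}(x,j_i)$, since their centers are more than $2a$ apart. By induction in topological order, the nodes that change are exactly those in the union of these sets. The output is not among them, which is a contradiction. ∎

## 5 Conclusion

The monotone complexity of $T^n_k$ is $\Theta(n\log\log k)$ for $4\le k\le\lceil n/2\rceil$, and that of majority is $\Theta(n\log\log n)$. In our counting circuit, the only superlinear cost comes from sorting groups of polylogarithmic size.

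The wiring is chosen by the probabilistic method, the constants are very large, and we made no attempt to minimize depth. We leave open whether majority has explicit monotone circuits of this size, and whether size $O(n\log\log n)$ and depth $O(\log n)$ can be achieved together.
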